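\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{Question}{Question}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defin}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\Lt}{\otimes^{\mathbf{L}}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rad}{rad}

\makeatletter
\def\paragraph{\@startsection{paragraph}{4}%
  \z@\z@{-\fontdimen2\font}%
  {\normalfont\bfseries}}
\makeatother

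\begin{document}

\title[The Generalised Tits Conjecture]{The Generalised Tits Conjecture for all Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that, in every Artin group, large powers of the central elements of the irreducible spherical standard parabolic subgroups satisfy no relations besides the evident commutations. This is the Generalised Tits Conjecture of Jankiewicz and Schreve. The proof gives explicit exponents, and rests on an inequality between intersection numbers defined on the derived category of a preprojective algebra.

As a consequence, every Artin group contains a right-angled Artin group with the same nerve up to subdivision.
\end{abstract}

\section{Introduction}

Much of what distinguishes one Artin group from another is recorded in the way its elements commute. For instance, Martin and Vaskou \cite{MV} recognise large-type Artin groups from their $\Z^2$-subgroups and their centralisers. Their argument uses the fact that, in dimension two, conjugates of standard generators with disjoint fixed trees have powers that generate a free group \cite{Mar}. In higher dimension such information is scarce, even for the most visible commuting elements of the group.

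These elements are the following. Let $A_\Gamma$ be an Artin group, and let $\T_\Gamma$ be the collection of irreducible spherical subsets of its standard generating set. Each $T\in\T_\Gamma$ has a Garside element $\Delta_T$, whose square $z_T=\Delta_T^2$ is central in the parabolic subgroup $A_T$. We call $z_T$ the \textbf{twist} of $T$, since in a braid group it is the Dehn twist about a curve surrounding consecutive punctures. Two twists commute if their subsets are nested or orthogonal, and in that case we call the subsets \textbf{compatible}. Let $R_\Gamma$ be the right-angled Artin group
$$R_\Gamma=\langle x_T \ (T\in \T_\Gamma) \mid [x_T,x_U]=1 \text{ whenever $T$ and $U$ are compatible}\rangle .$$

\begin{Question}
Do sufficiently large powers of the twists generate a copy of $R_\Gamma$?
\end{Question}

The Generalised Tits Conjecture of Jankiewicz and Schreve \cite{JS} predicts that they always do. Our main result confirms it, with no restriction on $\Gamma$. We write $h_T$ for the Coxeter number of $T$.

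\begin{thmA}
Let $A_\Gamma$ be any Artin group. For each $T\in\T_\Gamma$, let $n_T$ be an integer with $|n_T|\geq h_T^{10}$. Then the homomorphism
$$R_\Gamma\longrightarrow A_\Gamma,\qquad x_T\longmapsto z_T^{n_T}$$
is injective.
\end{thmA}

\medskip

The original conjecture of Tits concerns only the subsets with one element, that is, the squares of the standard generators. It was proved by Crisp and Paris \cite{CP}. Jankiewicz and Schreve proved their conjecture for locally reducible Artin groups, which include the two-dimensional ones, and for spherical Artin groups of types other than $E_6$, $E_7$ and $E_8$. They used it to find hyperbolic surface subgroups, answering questions of Gordon, Long and Reid. To our knowledge, the conjecture had remained open for these three spherical types, and for general Artin groups. The model for all these statements is the theorem of Koberda \cite{Kob} and Clay--Leininger--Mangahas \cite{CLM} that large powers of suitable mapping classes generate right-angled Artin groups; see \cite{Run} for effective bounds.

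Unlike the subgroup generated by the squares, which is free whenever $A_\Gamma$ is of large type, the subgroup in Theorem~A retains the local structure of the whole group. Recall that the \textbf{nerve} of an Artin group is the simplicial complex whose simplices are the non-empty spherical subsets of generators.

\begin{corB}
Every Artin group $A_\Gamma$ contains a right-angled Artin group whose nerve is a subdivision of the nerve of $A_\Gamma$. This subgroup has the same cohomological dimension and the same $\ell^2$-Betti numbers as $A_\Gamma$.
\end{corB}

The second sentence of Corollary~B uses the solution of the $K(\pi,1)$ conjecture in the recent preprint \cite{Ope}. Nothing else in this article depends on that preprint.

By Baudisch's theorem \cite{Bau}, two elements of the subgroup in Theorem~A either commute or generate a free group. It is not known to us whether any two elements of an Artin group have powers with this property. That question is Wise's power alternative, see \cite{Mar, HMS}, and we do not settle it here.

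\medskip

Let us describe the proof. On a surface, an arc that spirals many times around a curve must meet, many times, any other curve crossing that one. Inequalities expressing this fact, such as Ivanov's \cite{Iva}, drive the ping-pong arguments for Dehn twists. We replace the surface by the derived category of a preprojective algebra, on which a simply-laced Artin group acts \cite{IR, BIRS}. The idea of reading intersection numbers from such an action goes back to Khovanov and Seidel \cite{KS}, and Keating \cite{Kea} proved a version of Ivanov's inequality for the twist about a single spherical object. What is needed here is an inequality for the twist $z_T$ of a whole Dynkin diagram. The role of the spiral is played by projective modules over the preprojective algebra of $T$. We show that heavy twisting forces such modules to split off from the cohomology of an object, and that each of them is detected by every subset crossing $T$.

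Section~\ref{sec:background} collects the facts that we quote. In Section~\ref{sec:key} we define the intersection numbers and prove the key Proposition~\ref{prop:key}. In Section~\ref{sec:proof} we deduce Theorem~A, first for simply-laced groups and then in general.

\section{Background on Artin groups and preprojective algebras}\label{sec:background}

This section fixes the terminology and recalls the action of a simply-laced Artin group on a derived category.

\medskip

\paragraph{Artin groups and twists.}
Let $\Gamma$ be a finite simplicial graph with vertex set $S$, whose edges carry labels $m_{st}\geq 2$. Put $m_{st}=\infty$ if $s\neq t$ are not joined by an edge. The \textbf{Artin group} $A_\Gamma$ is generated by $S$, with one relation $sts\cdots=tst\cdots$, having $m_{st}$ letters on each side, for each edge. Adding the relations $s^2=1$ gives the Coxeter group. The \textbf{Coxeter diagram} has vertex set $S$ and joins $s$ to $t$ when $3\leq m_{st}\leq\infty$.

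A subset $T\subseteq S$ is \textbf{spherical} if it generates a finite subgroup of the Coxeter group. It is \textbf{irreducible} if it is non-empty and connected in the Coxeter diagram. If $T$ is both, its Garside element $\Delta_T$ is the element of $A_T=\langle T\rangle$ represented by any reduced word for the longest element of the Coxeter group of $T$.

\begin{lem}[\cite{BS}]\label{lem:coxeter}
For $T\in\T_\Gamma$, the twist $z_T=\Delta_T^2$ is central in $A_T$. It equals $c^{h_T}$, where $c$ is the product of the elements of $T$ in any order.
\end{lem}

\begin{defin}
Two subsets $T,U\in\T_\Gamma$ are \textbf{orthogonal} if they are disjoint and no edge of the Coxeter diagram joins them. They are \textbf{compatible} if they are orthogonal or if one contains the other. Otherwise, they \textbf{cross}.
\end{defin}

\paragraph{Preprojective algebras.}
Let $Q$ be a finite connected graph without loops, possibly with multiple edges, which is not a Dynkin diagram. Let $A_Q$ be the Artin group with a generator $\sigma_t$ for each vertex $t$, and with labels $2$, $3$ or $\infty$ for pairs of vertices joined by no edge, one edge or several edges. Its irreducible spherical subsets are those that span a diagram of type $A$, $D$ or $E$. We call them \textbf{Dynkin subsets}.

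Let $\Pi$ be the completed preprojective algebra of $Q$ over $\C$, with vertex idempotents $e_t$ and simple modules $S_t$. Modules are left modules unless stated otherwise, and undecorated tensor products, $\Tor$ and $\Ext$ are over $\Pi$. We put $M_t=e_tM$. Let $\D$ be the derived category of complexes of $\Pi$-modules whose total cohomology
$$H(X)=\bigoplus_{q\in\Z} H^q(X)$$
is finite-dimensional. The next lemma expresses the $2$-Calabi--Yau property of $\Pi$.

\begin{lem}[\cite{IR, BIRS}]\label{lem:CY}
Finite-dimensional left and right $\Pi$-modules have projective dimension at most $2$. Let $M$ be a finite-dimensional module.
\begin{enumerate}[(1)]
\item For the simple right module $S_t$, the spaces $\Tor_*(S_t,M)$ are the homology of a complex $M_t\to\bigoplus M_u\to M_t$, with one summand $M_u$ for each edge from $t$ to a vertex $u$.
\item For a finite-dimensional right module $N$ with linear dual $N^*$, there is an isomorphism $\Tor_2(N,M)\cong\Hom(N^*,M)$, natural in both variables.
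\end{enumerate}
\end{lem}

For a Dynkin subset $T$, put $e_T=\sum_{t\in T}e_t$ and
$$I_T=\Pi(1-e_T)\Pi,\qquad \Lambda_T=\Pi/I_T .$$
The algebra $\Lambda_T$ is the preprojective algebra of the diagram $T$. Note that $I_T^2=I_T$. A $\Pi$-module $M$ is a $\Lambda_T$-module exactly when $M_u=0$ for all $u\notin T$, so $\Lambda_T$-modules are closed under extensions.

\begin{lem}[\cite{IR, BIRS}]\label{lem:action}
The functors $I_{\{t\}}\Lt-$ are auto-equivalences of $\D$, and they satisfy the relations of $A_Q$ up to isomorphism. In the resulting action of $A_Q$ on isomorphism classes of objects, $\Delta_T$ acts as $I_T\Lt-$ for every Dynkin subset $T$.
\end{lem}

\begin{lem}[see \cite{BBK, MOV}]\label{lem:dynkin}
Let $T$ be a Dynkin subset with Coxeter number $h$, and let $\Lambda=\Lambda_T$.
\begin{enumerate}[(1)]
\item The algebra $\Lambda$ is self-injective. The bimodule $\Lambda^*$ is $\Lambda$ twisted by an automorphism that permutes the idempotents $e_t$ by an involution.
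\item We have $(\rad\Lambda)^{h-1}=0$ and $\dim\Lambda=|T|\,h(h+1)/6\leq h^3/6$.
\item Every indecomposable projective $\Lambda$-module $P$ has a simple socle, and $P_t\neq0$ for all $t\in T$.
\end{enumerate}
\end{lem}

Let $\s$ be the socle of $\Lambda$. It is a two-sided ideal, preserved by all automorphisms of $\Lambda$. For a finite-dimensional $\Lambda$-module $N$, we have
\begin{equation}\label{eq:socle}
\dim \s N=\text{the number of indecomposable projective summands of }N.
\end{equation}
Indeed, $\s P$ is a line for each indecomposable projective $P$. Conversely, if $x\in N_t$ and $\s x\neq0$, then the map $\Lambda e_t\to N$ defined by $x$ is injective, so it splits.

\section{An intersection inequality for twists}\label{sec:key}

We keep the graph $Q$ and the category $\D$ of the previous section.

\begin{defin}
Let $T$ be a Dynkin subset and let $X\in\D$. For $j\in\Z$, put
$$\mu_j=\dim\Tor_1\big(\Lambda_T,H(\Delta_T^jX)\big).$$
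The \textbf{intersection number} of $X$ with $T$ is $i_T(X)=\sum_{j\in\Z}\mu_j$.
\end{defin}

It may help to picture $X$ as an arc, $T$ as a curve, and $\mu_j$ as the number of strands across the curve that are straightened by $j$ half-twists. This section is devoted to the following statement.

\begin{prop}\label{prop:key}
Let $T$ be a Dynkin subset with Coxeter number $h$, and let $X\in\D$.
\begin{enumerate}[(1)]
\item The number $i_T(X)$ is finite, and $i_T(z_UX)=i_T(X)$ for every Dynkin subset $U$ compatible with $T$.
\item Let $U,V$ be Dynkin subsets that cross $T$. Let $t\in T$, and let $g$ be a product of powers of twists of Dynkin subsets that are compatible with $T$ and do not contain $t$. Then for every $n\in\Z$,
$$i_U(X)+i_V(z_T^n\,gX)\ \geq\ \Big(\frac{8|n|}{h^{10}}-2\Big)\, i_T(X).$$
\end{enumerate}
\end{prop}

The point of the second part is that the bound does not depend on $g$. We will reach it through a series of lemmas. Throughout, we write $I$, $\Lambda$ and $\Delta$ for $I_T$, $\Lambda_T$ and the functor $I_T\Lt-$. For a module $M$, let $L(M)$ be its largest $\Lambda$-submodule and let $B(M)=M/IM$ be its largest $\Lambda$-quotient. The inclusion $I\subseteq\Pi$ gives a natural triangle
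$$\Delta X\xrightarrow{\ \theta\ }X\longrightarrow\Lambda\Lt X .$$

\begin{lem}\label{lem:basic}
There is an automorphism $\nu$ of $\Lambda$, permuting the $e_t$ by an involution, such that the following hold for all $X\in\D$.
\begin{enumerate}[(1)]
\item The kernel and cokernel of $\theta\colon H(\Delta X)\to H(X)$ are $\Lambda$-modules. Its restriction $I\cdot H(\Delta X)\to I\cdot H(X)$ is surjective, with kernel $\Tor_1(\Lambda,H(X))$.
\item There is a natural $\nu$-semilinear bijection $B(H^q(\Delta X))\to L(H^{q+1}(X))$.
\item If $H(X)$ is a $\Lambda$-module, then $H(\Delta X)$ is a $\Lambda$-module of the same dimension.
\item The map $B(H(\Delta X))\to B(H(X))$ induced by $\theta$ factors through a projective $\Lambda$-module.
\end{enumerate}
\end{lem}

\begin{proof}
The kernel and cokernel in (1) are subquotients of $H(\Lambda\Lt X)$, so they are $\Lambda$-modules. The right module $I$ has projective dimension at most $1$, and $\Tor_1(I,-)=\Tor_2(\Lambda,-)$. Truncating $X$ therefore gives natural exact sequences
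$$0\to I\otimes H^q(X)\to H^q(\Delta X)\to\Tor_2(\Lambda,H^{q+1}(X))\to0,$$
and $\theta$ restricts to the multiplication map on the first term. Since $I^2=I$ and $I$ kills the last term, the first term is exactly $I\cdot H^q(\Delta X)$. This proves (1). By Lemmas~\ref{lem:CY} and~\ref{lem:dynkin}, the module $\Tor_2(\Lambda,M)\cong\Hom_\Lambda(\Lambda^*,L(M))$ is $L(M)$ twisted by a fixed automorphism, which proves (2). If $IM=0$, then $I\otimes M=I^2\otimes M=0$ and $L(M)=M$, so (3) follows.

For (4), fix a degree $q$. By (2), any morphism that is an isomorphism on $H^{q+1}$ induces an isomorphism on $B(H^q(\Delta\,\cdot\,))$. By naturality, we may truncate and assume that the only cohomology modules of $X$ are $M=H^q(X)$ and $M'=H^{q+1}(X)$. Then $X$ is given by a class $\xi\in\Ext^2(M',M)$. Pushing $\xi$ forward along $M\to B(M)$, we may also assume that $M$ is a $\Lambda$-module. Choose a surjection $F\to M$ from a finite-dimensional projective $\Lambda$-module. As $\Ext^3(M',-)=0$, the class $\xi$ lifts to $\Ext^2(M',F)$. This gives a morphism $X'\to X$ that is an isomorphism on $H^{q+1}$, with $H^q(X')=F$. By naturality, our map factors through $F$.
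\end{proof}

\begin{notation}
Fix $X\in\D$. Put $X_j=\Delta^jX$ and $H_j=H(X_j)$, and write $L_j=L(H_j)$ and $B_j=B(H_j)$. Let
$$K_j=L_j\cap IH_j,\qquad J_j,\qquad C_j=H_j/(L_j+IH_j)$$
be the kernel, the image and the cokernel of the map $L_j\to B_j$. Put $k_j=\dim K_j$ and $c_j=\dim C_j$. We use the letter $\theta$ for the morphisms $X_{j+1}\to X_j$ and for all the maps they induce. Composing the bijection of Lemma~\ref{lem:basic}(2) with $L_j\to B_j$ gives a second family of maps
$$\rho\colon B_{j+1}\longrightarrow B_j .$$
These are $\nu$-semilinear and raise the cohomological degree by $1$, while $\theta$ is linear and preserves the degree. The image of $\rho$ is $J_j$, its cokernel is $C_j$, and we identify its kernel with $K_j$.
\end{notation}

The two bimodule morphisms $I\Lt I\to I$ induced by $I\subseteq\Pi$ agree, since both factor through $H^0=I\otimes I$ and are given there by multiplication. So $\Delta$ carries $\theta\colon X_{j+1}\to X_j$ to $\theta\colon X_{j+2}\to X_{j+1}$. This has two consequences. First, by naturality in Lemma~\ref{lem:basic}(2), the identifications of $B_{j+1}$ with $L_j$ commute with $\theta$, and hence
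$$\theta\rho=\rho\theta .$$
Second, by Lemma~\ref{lem:basic}(3), the dimension of $H(\Lambda\Lt X_j)$ does not depend on $j$.

\begin{lem}\label{lem:exact}
The map $\theta\colon K_{j+1}\to K_j$ is surjective with kernel $\Tor_1(\Lambda,H_j)$, and the map $\theta\colon C_{j+1}\to C_j$ is injective. Moreover, for $m\geq1$, put
$$N^m_j=\ker(\theta^m\colon B_j\to B_{j-m}),\qquad G^m_j=B_j/\theta^mB_{j+m}.$$
Then:
\begin{enumerate}[(a)]
\item $\rho\colon N^m_{j+1}\to N^m_j$ is surjective, with kernel of dimension $k_j-k_{j-m}$;
\item $\rho\colon G^m_{j+1}\to G^m_j$ is injective, with cokernel of dimension $c_j-c_{j+m}$.
\end{enumerate}
\end{lem}

\begin{proof}
The kernel of $\theta\colon H_{j+1}\to H_j$ is a $\Lambda$-module, so $\theta^{-1}(L_j)=L_{j+1}$. Both claims of the first sentence follow from this equality and from the surjectivity of $IH_{j+1}\to IH_j$ in Lemma~\ref{lem:basic}(1).

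Thus $\theta^m$ is surjective on the kernels of $\rho$ and injective on its cokernels. Let $y\in N^m_j$. Its class in $C_j$ is killed by $\theta^m$, so $y=\rho x$ for some $x$. Then $\theta^mx\in\ker\rho$, so $\theta^mx=\theta^mx'$ with $x'\in\ker\rho$. The element $x-x'$ lies in $N^m_{j+1}$ and maps to $y$. The kernel in (a) is the kernel of $\theta^m\colon K_j\to K_{j-m}$, which proves (a).

Suppose now that $\rho x=\theta^my$. As before $y=\rho y'$ for some $y'$. Then $x-\theta^my'$ lies in $\ker\rho$, hence in the image of $\theta^m$. This gives the injectivity in (b), and the cokernel is $C_j/\theta^mC_{j+m}$.
\end{proof}

\begin{lem}\label{lem:convex}
Let $f(j)=\dim H_j$. Then
\begin{equation}\label{eq:mu}
k_{j+1}-k_j=\mu_j=c_{j-1}-c_j,\qquad f(j+1)-2f(j)+f(j-1)=2\mu_j .
\end{equation}
The number $i_T(X)$ is finite, and
\begin{equation}\label{eq:slope}
i_T(X)=\lim_{j\to\infty}\frac{f(j)+f(-j)}{2j},\qquad |f(j+1)-f(j)|\leq 2\,i_T(X).
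\end{equation}
Finally, for each vertex $t$, the function $n\mapsto\dim(H_{2n})_t$ is convex.
\end{lem}

\begin{proof}
The equality $k_{j+1}-k_j=\mu_j$ is part of Lemma~\ref{lem:exact}. Apply the snake lemma to $\theta$ and the sequences $0\to IH_j\to H_j\to B_j\to0$. It gives
$$\dim H(\Lambda\Lt X_j)=\mu_j+\dim N^1_{j+1}+\dim G^1_j .$$
The left-hand side does not depend on $j$. Comparing $j+1$ with $j$ and using Lemma~\ref{lem:exact}, we get $(\mu_{j+1}-\mu_j)+\mu_j-(c_j-c_{j+1})=0$. So $c_j-c_{j+1}=\mu_{j+1}$.

Use bold letters for the dimension vectors of $H_j,B_j,K_j,C_j$, and let $\pi$ be the involution by which $\nu$ permutes the coordinates. Lemmas~\ref{lem:basic} and~\ref{lem:exact} give
$$\mathbf h_{j+1}-\mathbf h_j=(\mathbf k_{j+1}-\mathbf k_j)+(\mathbf b_{j+1}-\mathbf b_j),\qquad \mathbf b_{j+1}=\pi(\mathbf b_j+\mathbf k_j-\mathbf c_j).$$
Summing the coordinates yields $f(j+1)-f(j)=k_{j+1}-c_j$, which completes the proof of \eqref{eq:mu}. These differences are bounded in absolute value by the constant $\dim H(\Lambda\Lt X_j)$. Hence $i_T(X)$ is finite, and $2i_T(X)$ is the difference between the slopes of the convex function $f$ at $+\infty$ and at $-\infty$. As $f\geq0$, the first slope is non-negative and the second is non-positive. This proves \eqref{eq:slope}.

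Applying the two vector identities twice gives
$$\mathbf h_{j+2}-\mathbf h_j=\mathbf k_{j+2}-\mathbf c_j+\pi(\mathbf k_{j+1}-\mathbf c_{j+1}).$$
By Lemma~\ref{lem:exact}, every coordinate of the right-hand side is non-decreasing in $j$. This is the last assertion.
\end{proof}

\begin{lem}\label{lem:invariance}
If $U$ is compatible with $T$, then $i_T(z_UX)=i_T(X)$.
\end{lem}

\begin{proof}
There are two cases to consider.
\smallskip

\noindent\underline{Case 1}: $T$ is contained in $U$ or orthogonal to $U$. We first observe that $\dim H(z_UW)=\dim H(W)$ whenever $H(W)$ is a $\Lambda_T$-module. If $T\subseteq U$, this is Lemma~\ref{lem:basic}(3) applied to $U$. If $T$ and $U$ are orthogonal, then $\Lambda_U\Lt W=0$ by Lemma~\ref{lem:CY}(1), so $z_UW\cong W$.

Take for $W$ the cone of the iterate of $\theta$ that relates $X_j$ and $X_0$. Then $\dim H(W)$ and $\dim H(z_UW)$ differ from $f(j)$ and $\dim H(z_UX_j)$, respectively, by amounts bounded independently of $j$. Since $z_U$ commutes with $\Delta_T$, we get
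$$\dim H(\Delta_T^jz_UX)=f(j)+O(1),$$
and we conclude by \eqref{eq:slope}.
\smallskip

\noindent\underline{Case 2}: $U\subseteq T$. By Case 1 with the roles exchanged, $i_U(z_T^nX)=i_U(X)$ for all $n\in\Z$. The inequality in \eqref{eq:slope}, applied to $U$, then gives
$$|\dim H(z_T^nz_UX)-\dim H(z_T^nX)|\leq4\,i_U(X).$$
We conclude by computing the limit in \eqref{eq:slope} along even integers.
\end{proof}

We now turn to the spirals. Put $p_j=\dim\s J_j$ and $p(X)=p_0$. By \eqref{eq:socle}, the module $J_0$ has a projective summand $P$ with $p(X)$ indecomposable summands. The inclusion $P\subseteq J_0$ lifts to $L_0$ because $P$ is projective over $\Lambda$, and the inclusion $P\subseteq B_0$ splits because $P$ is injective over $\Lambda$. Hence
\begin{equation}\label{eq:summand}
P\text{ is a direct summand of the $\Pi$-module }H(X).
\end{equation}
The next lemma shows that such summands are seen by every subset that crosses~$T$.

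\begin{lem}\label{lem:cross}
Let $U$ be a Dynkin subset that crosses $T$. Then $\Tor_1(\Lambda_U,P)\neq0$ for every indecomposable projective $\Lambda_T$-module $P$. In particular, $p(X)\leq i_U(X)$.
\end{lem}

\begin{proof}
Suppose that $\Tor_1(\Lambda_U,P)=0$, and put $\bar P=P/I_UP$. For $u\in U$, the five-term exact sequence for the change of rings $\Pi\to\Lambda_U$ gives a surjection and an isomorphism
$$\Tor_2(S_u,P)\twoheadrightarrow\Tor_2^{\Lambda_U}(S_u,\bar P),\qquad \Tor_1(S_u,P)\cong\Tor_1^{\Lambda_U}(S_u,\bar P).$$
By naturality, the surjection factors through $\Tor_2(S_u,P)\to\Tor_2(S_u,\bar P)$. By Lemma~\ref{lem:CY}(2), this last map is $\Hom(S_u,P)\to\Hom(S_u,\bar P)$. It is zero: as $T\not\subseteq U$, Lemma~\ref{lem:dynkin}(3) shows that $I_UP$ is non-zero, so it contains the socle of $P$.

Thus $\Tor_2^{\Lambda_U}(S_u,\bar P)=0$ for all $u\in U$. The module $\bar P$ has finite projective dimension over the self-injective algebra $\Lambda_U$, so it is projective. It follows that $\Tor_1(S_u,P)=0$ for all $u\in U$. However, $U$ is connected and crosses $T$, so it contains a vertex $u\notin T$ adjacent to $T$. For this vertex $\Tor_1(S_u,P)\neq0$, by Lemmas~\ref{lem:CY}(1) and~\ref{lem:dynkin}(3). This is a contradiction.

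Finally, \eqref{eq:summand} gives $p(X)\leq\dim\Tor_1(\Lambda_U,H(X))\leq i_U(X)$.
\end{proof}

It remains to show that twisting produces projective summands. The second step of the proof below is an argument in the spirit of the Harada--Sai lemma \cite{HS}.

\begin{lem}\label{lem:spiral}
With $\kappa=h^5/2$, we have
$$\sum_{j\in\Z}|j|\,\mu_j\ \leq\ \kappa\,\big(p(X)+i_T(X)\big).$$
\end{lem}

\begin{proof}
Write $i=i_T(X)$. We estimate in two ways the rank $r$ of the map
$$\theta^h\rho^h\colon B_{2h}\longrightarrow B_0 .$$

\noindent\underline{Step 1}: \emph{We have $p_{j+1}\leq p_j+i$ for all $j$.}

Both $\theta$ and $\rho$ send $J_{j+1}$ into $J_j$, hence $\s J_{j+1}$ into $\s J_j$. So it is enough to show that the $\C$-linear map $\theta+\rho\colon B_{j+1}\to B_j$ has a kernel of dimension at most $i$. Let $x$ be a non-zero element of this kernel, with homogeneous components $x_a$, and let $x_q$ be its component of highest degree. Then $\rho x_q=0$, and $\theta x_a=-\rho x_{a-1}$ for all $a$. Since $\theta$ and $\rho$ commute, we get
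$$\theta^mx_q=(-1)^m\rho^mx_{q-m}=0\quad\text{for $m$ large.}$$
So $x_q$ lies in the subspace of $K_j$ killed by a power of $\theta$. By Lemma~\ref{lem:exact}, this subspace has dimension $\sum_{a<j}\mu_a\leq i$. A subspace of a finite-dimensional graded space has the same dimension as its space of leading terms, so the claim follows.
\smallskip

\noindent\underline{Step 2}: \emph{We have $r\leq\frac16h^5\,(p(X)+i)$.}

Put $\ell=h-1$. Our map factors through $\theta(\rho\theta)^\ell\colon B_{2\ell+1}\to B_0$. By Lemma~\ref{lem:basic}(4), each map $\theta\colon B_{2a+1}\to B_{2a}$ factors through a projective $\Lambda$-module $F_a$. Hence $r$ is at most the rank of $\phi_1\cdots\phi_\ell$, where $\phi_a$ is the composition
$$F_a\longrightarrow B_{2a}\xrightarrow{\ \rho\ }J_{2a-1}\subseteq B_{2a-1}\longrightarrow F_{a-1}.$$
Decompose $J_{2a-1}$ as the sum of a projective module and a module without projective summands, and write $\phi_a=\phi_a'+\phi_a''$ accordingly. By \eqref{eq:socle}, the rank of $\phi_a'$ is at most $p_{2a-1}\dim\Lambda$.

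A homomorphism from a module without projective summands to a projective module has its image in the radical. So $\phi_a''$ is a semilinear map with image in $\rad F_{a-1}$. Since $(\rad\Lambda)^\ell=0$, we get $\phi_1''\cdots\phi_\ell''=0$, and therefore
$$\phi_1\cdots\phi_\ell=\sum_{a=1}^{\ell}\phi_1''\cdots\phi_{a-1}''\,\phi_a'\,\phi_{a+1}\cdots\phi_\ell .$$
Using Step 1, we obtain
$$r\leq\dim\Lambda\cdot\sum_{a=1}^{\ell}p_{2a-1}\leq\dim\Lambda\cdot\big(\ell\,p(X)+\ell^2\,i\big),$$
and Lemma~\ref{lem:dynkin}(2) gives the claim.
\smallskip

\noindent\underline{Step 3}: \emph{We have $r\geq\sum_{j<0}(|j|-1)\mu_j$ and $r\geq\sum_{j>2h}(j-2h)\mu_j$.}

Let $m\geq h$, and put $d_j=\dim N^m_j-\dim N^h_j\geq0$. This is the rank of $\theta^h$ on $N^m_j$. By Lemma~\ref{lem:exact}(a), the map $\rho^h\colon N^m_{2h}\to N^m_h$ is surjective, so $r\geq d_h$. The same lemma gives $d_{j+1}-d_j=k_{j-h}-k_{j-m}$. Hence
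$$r\geq\sum_{j<h}(k_{j-h}-k_{j-m}).$$
By \eqref{eq:mu}, the right-hand side tends to $\sum_{j<0}\sum_{a<j}\mu_a=\sum_{a<0}(|a|-1)\mu_a$ as $m\to\infty$.

Similarly, put $d_j'=\dim G^m_j-\dim G^h_j\geq0$. This is the rank of $\theta^h\colon B_{j+h}\to G^m_j$. By Lemma~\ref{lem:exact}(b), the map $\rho^h\colon G^m_h\to G^m_0$ is injective, so $r\geq d'_h$. The same lemma gives $d'_j-d'_{j+1}=c_{j+h}-c_{j+m}$. Hence
$$r\geq\sum_{j\geq h}(c_{j+h}-c_{j+m}).$$
By \eqref{eq:mu}, the right-hand side tends to $\sum_{j\geq2h}\sum_{a>j}\mu_a=\sum_{a>2h}(a-2h)\mu_a$.
\medskip

Step 3 gives $\sum_j|j|\mu_j\leq2r+2hi$. We conclude by Step 2, as $h^5/3+2h\leq h^5/2$ for $h\geq2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Part (1) is contained in Lemmas~\ref{lem:convex} and~\ref{lem:invariance}. For (2), write $i=i_T(X)$, and consider the function
$$\varphi_X(a)=\dim H(z_T^aX)_t\qquad(a\in\Z)$$
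and its second difference $\delta_X(a)=\varphi_X(a+1)-2\varphi_X(a)+\varphi_X(a-1)$. By Lemma~\ref{lem:convex}, this second difference is non-negative, and the same holds at every other vertex. Their sum over all vertices is computed by \eqref{eq:mu}, so
$$0\leq\delta_X(a)\leq2\mu_{2a-1}+4\mu_{2a}+2\mu_{2a+1}.$$
Together with Lemma~\ref{lem:spiral}, this gives
\begin{equation}\label{eq:upper}
\sum_a|a|\,\delta_X(a)\leq2\sum_j|j|\,\mu_j\leq2\kappa\,(p(X)+i).
\end{equation}

By \eqref{eq:summand} and Lemma~\ref{lem:dynkin}(3), we have $p(z_T^aX)\leq\varphi_X(a)$. Applying Lemma~\ref{lem:spiral} to $z_T^aX$ therefore yields $\sum_j|j-2a|\,\mu_j\leq\kappa(\varphi_X(a)+i)$. Letting $a$ tend to $\pm\infty$, we obtain
\begin{equation}\label{eq:lower}
\sum_a\delta_X(a)=\lim_{a\to\infty}\frac{\varphi_X(a)+\varphi_X(-a)}{a}\geq\frac{4i}{\kappa}.
\end{equation}

Now let $Y=z_T^ngX$. By part (1), we have $i_T(Y)=i$. The twist of a subset not containing $t$ does not change the dimension of the cohomology at $t$, by Lemma~\ref{lem:basic}(1) applied to that subset. As $g$ commutes with $z_T$, it follows that $\varphi_Y(a)=\varphi_X(a+n)$. We apply \eqref{eq:lower} to $X$, and \eqref{eq:upper} to both $X$ and $Y$:
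$$\frac{4|n|\,i}{\kappa}\leq\sum_a\big(|a|+|a-n|\big)\,\delta_X(a)\leq2\kappa\,\big(p(X)+p(Y)+2i\big).$$
By Lemma~\ref{lem:cross}, we have $p(X)\leq i_U(X)$ and $p(Y)\leq i_V(Y)$. Since $2/\kappa^2=8/h^{10}$, the result follows.
\end{proof}

\section{Relations between large powers of twists}\label{sec:proof}

We now prove Theorem~A, by showing that the following words are non-trivial.

\begin{defin}
A product $z_{T_L}^{n_L}\cdots z_{T_1}^{n_1}$ with $L\geq1$ is a \textbf{reduced large word} if $|n_a|\geq h_{T_a}^{10}$ for all $a$, and if whenever $a<b$ and $T_a=T_b$, there is an index $c$ with $a<c<b$ such that $T_c$ crosses $T_a$.
\end{defin}

\paragraph{The simply-laced case.}
As in \cite{CLM}, we work with the natural partial order on the syllables of a word. The main point is to choose a chain along which Proposition~\ref{prop:key} applies.

\begin{prop}\label{prop:simply}
Let $Q$ be a finite graph without loops or multiple edges. Then every reduced large word is non-trivial in $A_Q$.
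\end{prop}

\begin{proof}
Let $w=y_L\cdots y_1$ be such a word, with $y_a=z_{T_a}^{n_a}$. Add to $Q$ a vertex $o$, joined by two edges to every other vertex. The new graph is connected and is not a Dynkin diagram. We apply Section~\ref{sec:key} to it, and let $A_Q$ act on the corresponding category $\D$. The Dynkin subset $\{o\}$ crosses every $T_a$. Put $T_0=T_{L+1}=\{o\}$ and $y_0=y_{L+1}=1$.

Let $\prec$ be the strict partial order on $\{0,\dots,L+1\}$ generated by the relations $a\prec b$ for $a<b$ with $T_a$ crossing $T_b$. Its least element is $0$ and its greatest element is $L+1$. Incomparable indices have compatible subsets, and these subsets are distinct because $w$ is reduced.

For a downward closed set of indices $E$, let $X_E$ be the object obtained from $S_o$ by applying the elements $y_a$, $a\in E$, in an order that respects $\prec$. Up to isomorphism it does not depend on that order. For an index $b$, put
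$$v(b)=i_{T_b}(X_E),$$
where $E$ is any downward closed set that contains every $a\prec b$ and no $a\succ b$. This does not depend on $E$. Indeed, $E$ is obtained from $\{a : a\prec b\}$ by successively adding indices that are equal to $b$ or incomparable with it, and Proposition~\ref{prop:key}(1) applies at each step. In particular,
$$v(0)=i_{\{o\}}(S_o),\qquad v(L+1)=i_{\{o\}}(wS_o).$$
We have $v(0)=0$ by \eqref{eq:slope}, since $\Delta_{\{o\}}$ sends $S_o$ to a shift of itself. So it suffices to prove that $v(L+1)>0$.

Among the chains $0=b_0\prec b_1\prec\dots\prec b_{k+1}=L+1$ of greatest length, choose one that maximises $\sum_j|T_{b_j}|$. No index lies strictly between two consecutive terms, so consecutive terms have crossing subsets. The only index below $b_1$ is $0$, and $S_o$ is the projective module of $\Lambda_{\{o\}}=\C$. Hence Lemma~\ref{lem:cross} gives
$$v(b_1)=i_{T_{b_1}}(S_o)>0=v(b_0).$$

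\paragraph{Claim.} For $1\leq j\leq k$, we have $v(b_{j-1})+v(b_{j+1})\geq2\,v(b_j)$.

\medskip

Let $T=T_{b_j}$, and let $F$ be the set of indices $a$ with $b_{j-1}\prec a\prec b_{j+1}$. As the chain has greatest length, the elements of $F$ are pairwise incomparable. So their subsets are distinct and pairwise compatible. Any $a\in F$ could replace $b_j$ in the chain, so $|T_a|\leq|T|$. Consequently, for $a\in F\setminus\{b_j\}$, the subset $T_a$ is either orthogonal to $T$ or properly contained in $T$. The maximal subsets of the second kind are pairwise orthogonal, so they cannot cover the connected set $T$. Thus some $t\in T$ belongs to none of the $T_a$ with $a\in F\setminus\{b_j\}$.

Let $g$ be the product of the $y_a$ with $a\in F\setminus\{b_j\}$. The set $E=\{a : a\prec b_{j+1}\}\setminus F$ is downward closed. It can be used to compute both $v(b_{j-1})$ and $v(b_j)$, while $E\cup F$ can be used to compute $v(b_{j+1})$. With $X=X_E$, this reads
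$$v(b_{j-1})=i_{T_{b_{j-1}}}(X),\qquad v(b_j)=i_T(X),\qquad v(b_{j+1})=i_{T_{b_{j+1}}}\big(z_T^{n_{b_j}}gX\big).$$
Since $|n_{b_j}|\geq h_T^{10}$, the Claim follows from Proposition~\ref{prop:key}(2).

\medskip

The sequence $v(b_j)$ is therefore convex, and its first increment is positive. So it is increasing, and $v(L+1)>0$.
\end{proof}

\paragraph{The case of arbitrary labels.}
We reduce to the previous case by unfolding, a construction of Crisp \cite{Cri} and Paris \cite{Par} that is also used in \cite{JS}. We will not need to know that the resulting homomorphism is injective.

\begin{lem}\label{lem:unfold}
For every Artin group $A_\Gamma$, there exist a finite graph $Q$ without loops or multiple edges and a homomorphism $\psi\colon A_\Gamma\to A_Q$ with the following property. To each $T\in\T_\Gamma$ corresponds a non-empty family $\widetilde T$ of pairwise orthogonal Dynkin subsets of $Q$, such that:
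\begin{enumerate}[(1)]
\item every member of $\widetilde T$ has Coxeter number $h_T$, and $\psi(z_T)=\prod_{U\in\widetilde T}z_U$;
\item the families $\widetilde T$ and $\widetilde{T'}$ have no common member if $T\neq T'$;
\item if $T$ crosses $T'$, then every member of $\widetilde T$ crosses some member of $\widetilde{T'}$.
\end{enumerate}
\end{lem}

\begin{proof}
For each edge $\{s,t\}$ of the Coxeter diagram, put $m'_{st}=m_{st}$ if this label is finite, and $m'_{st}=3$ otherwise. Let $K$ be a positive common multiple of the numbers $m'_{st}-1$. The vertex set of $Q$ is $S\times\{1,\dots,K\}$, which we view as lying over $S$. For each edge $\{s,t\}$ of the Coxeter diagram, partition the vertices over $s$ and $t$ into paths with $m'_{st}-1$ vertices that alternate between the two fibres. This is possible, since two such paths starting in different fibres use $m'_{st}-1$ vertices from each fibre. The edges of $Q$ are the edges of all these paths.

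Let $\psi(s)$ be the product of the commuting generators lying over $s$. In the Artin group of type $A_{m-1}$, let $a$ and $b$ be the products of the odd-numbered and of the even-numbered generators. Then both alternating words of length $m$ in $a$ and $b$ represent the Garside element. So $\psi$ is a homomorphism.

Let $\widetilde T$ be the set of connected components of the subgraph of $Q$ lying over $T$. Each of them projects onto $T$, which gives (2). The diagram of $T$ is a tree with at most one label greater than $3$, and the edges labelled $3$ lift to perfect matchings. If no label exceeds $3$, the components are copies of $T$. Otherwise, each component consists of one path with a copy of a branch of $T$ attached at each vertex, and its type is as follows:
$$
\begin{array}{c|ccccc}
T & I_2(m) & B_n & F_4 & H_3 & H_4\\ \hline
\text{component} & A_{m-1} & A_{2n-1}\text{ or }D_{n+1} & E_6 & D_6 & E_8\\
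\text{Coxeter number} & m & 2n & 12 & 10 & 30
\end{array}
$$
In every case the Coxeter number is that of $T$. The image under $\psi$ of the product of the elements of $T$ uses each vertex over $T$ exactly once, so (1) follows from Lemma~\ref{lem:coxeter}.

Finally, suppose that $T$ crosses $T'$, and let $U\in\widetilde T$. If $T$ meets $T'$, then $U$ meets some $U'\in\widetilde{T'}$. Otherwise, some $s\in T$ is adjacent to some $t\in T'$ in the Coxeter diagram. Every vertex over $s$ has a neighbour over $t$, so $U$ is adjacent to some $U'\in\widetilde{T'}$. In both cases $U$ and $U'$ are not nested, because their projections are not. Hence they cross.
\end{proof}

All the ingredients are now in place.

\begin{proof}[Proof of Theorem~A]
The homomorphism is well defined, as compatible subsets have commuting twists. Let $x$ be a non-trivial element of $R_\Gamma$, and write it as a product of non-trivial powers of generators with as few factors as possible. Between two powers of the same $x_T$ there is a power of some $x_{T'}$ with $T'$ crossing $T$, since otherwise the two could be merged. So the image of $x$ in $A_\Gamma$ is a reduced large word.

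Apply $\psi$, and expand each power of $z_T$ using Lemma~\ref{lem:unfold}(1). By parts (1), (2) and (3) of that lemma, the result is a reduced large word in $A_Q$. It is non-trivial by Proposition~\ref{prop:simply}, so the image of $x$ in $A_\Gamma$ is non-trivial.
\end{proof}

\begin{proof}[Proof of Corollary~B]
Let $\Sigma$ be the nerve of $A_\Gamma$. The nerve of $R_\Gamma$ is the complex of pairwise compatible families in $\T_\Gamma$, which is a subdivision of $\Sigma$ \cite{JS}. So the first assertion follows from Theorem~A.

The Salvetti complexes of both groups have dimension $\dim\Sigma+1$, and they are aspherical by \cite{Ope}. Both groups contain a free abelian group of rank $\dim\Sigma+1$, so this is their common cohomological dimension. By Davis and Leary \cite{DL}, the $k$-th $\ell^2$-Betti number of the universal cover of a Salvetti complex is the $(k-1)$-st reduced Betti number of the nerve. It is therefore the same for the two groups.
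\end{proof}

\begin{rem}
We have not tried to optimise the bound $h_T^{10}$, and it does not recover the sharp exponent of \cite{CP} for the standard generators. Some lower bound on the exponents is necessary, however. In the braid group on four strands, the six twists generate the pure braid group, whose second Betti number is $11$. The corresponding group $R_\Gamma$ is defined by the cone over a pentagon, and its second Betti number is $10$. So the homomorphism is not injective when all the $n_T$ are equal to $1$.
\end{rem}

\end{document}
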